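\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ht}{\mathrm{Ht}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{100\% of odd hyperelliptic curves, ordered by naive height,\\ have no nontrivial rational points of polynomial height}
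\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $g\geq 2$, and order the hyperelliptic curves
\[ y^2=a_0x^{2g+1}+a_1x^{2g}+\dots+a_{2g+1} \qquad (a_i\in\Z) \]
by $H=\max_i|a_i|$. We prove that 100\% of them have trivial 2-Selmer set and that, for every $N$, 100\% have no affine rational point of height at most $H^N$. Any polynomial height bound in the Mordell conjecture therefore implies that 100\% of these curves have exactly one rational point.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Context.} Fix $g\geq2$ and put $n=2g+1$. A separable polynomial
\[ f(x)=a_0x^n+a_1x^{n-1}+\dots+a_n\in\Z[x] \]
of degree $n$ defines a smooth projective curve $C_f:y^2=f(x)$ of genus $g$. It has a rational point $P_\infty$ at infinity, which we use to embed it in its Jacobian $J_f$. Every hyperelliptic curve of genus $g$ over $\Q$ with a rational Weierstrass point has such an equation. One expects that a random curve of this kind has no rational point besides $P_\infty$.

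For monic $f$, ordered by $\max|a_i|^{1/i}$, this is a conjecture of Poonen and Stoll \cite[Remark 10.11]{PS}. Building on work of Bhargava and Gross \cite{BG}, they proved it for a proportion of curves that is positive for $g\geq3$ and tends to 1 as $g\to\infty$. In a fixed genus, Laga and Thorne \cite[Theorem 1.2]{LT1} showed that 100\% of the monic curves have no affine point whose $x$-coordinate has height below the $(2g-1-\epsilon)$th power of the height of $f$. They compared this with the prediction \cite{Ih} that the height of every rational point is bounded by \emph{some} fixed power of the height of $f$. To turn such a comparison into a proof that there are no points, one wants to exclude every power.

\paragraph{Results of this paper.} We exclude every power when all the coefficients of $f$, including the leading one, are chosen at random. Put $\Ht(f)=\max_i|a_i|$, and let $\cF(X)$ be the set of separable $f\in\Z[x]$ of degree $n$ with $\Ht(f)\leq X$. A property holds for \emph{100\% of $f$} if the proportion of $\cF(X)$ satisfying it tends to 1. We write $h$ for the logarithmic Weil height.

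\begin{theorem}\label{thm_height}
For every $g\geq2$ and every $N>0$,
\[ \lim_{X\to\infty}\frac{\#\{f\in\cF(X):\exists P\in C_f(\Q)-\{P_\infty\},\ h(x(P))\leq N\log\Ht(f)\}}{\#\cF(X)}=0. \]
\end{theorem}

This is deduced from a theorem in which heights of points play no role. The \emph{2-Selmer set} of $C_f$ \cite{BS} is the set of classes in $H^1(\Q,J_f[2])$ that come from a point of $C_f$ over every completion of $\Q$. It always contains the trivial class.

\begin{theorem}\label{thm_selmer}
Let $g\geq2$ and $k\geq1$. For 100\% of $f$, the 2-Selmer set of $C_f$ is trivial and
\[ C_f(\Q)\subset 2^kJ_f(\Q). \]
\end{theorem}

Theorem \ref{thm_height} immediately gives the following form of the Poonen--Stoll conjecture.

\begin{corollary}\label{cor_mordell}
Let $g\geq2$. Suppose that there is a constant $c_g$ such that
\begin{equation}\label{eq_mordell}
h(x(P))\leq c_g(1+\log\Ht(f))
\end{equation}
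for all separable $f\in\Z[x]$ of degree $n$ and all $P\in C_f(\Q)-\{P_\infty\}$. Then $C_f(\Q)=\{P_\infty\}$ for 100\% of $f$.
\end{corollary}

The size of $c_g$ is irrelevant here. An explicit bound for plane curves that contains \eqref{eq_mordell} is recorded in \cite[\S2.1, Assumption 1]{Cub}, together with a report that a formal proof of it has been checked in Lean. We have not seen that proof, and so keep \eqref{eq_mordell} as a hypothesis. It is used nowhere else in this paper. Without it, one can still exclude points of arbitrary height in some cases.

\begin{corollary}\label{cor_uncond}
Let $g\geq2$ and let $S$ be a finite set of primes. For 100\% of $f$, the equation $y^2=f(x)$ has no solution in $S$-integers, and the smooth projective curve $y^2=f(x^2)$, of genus $2g$, has no rational point.
\end{corollary}

\paragraph{Methods.} The source of the obstruction is the set of primes dividing $a_0$. At a typical such prime $p$, the curve degenerates to the union of a conic and a curve $C'$ of genus $g-1$. A local point that reduces to the conic has trivial image in the Jacobian of $C'$, and this restricts its descent class. A 2-Selmer element selects one of the two components at each such prime. Up to bounded factors, it thus determines a factorisation $a_0=de$, where $d$ collects the primes at which the conic is selected.

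We attach to this Selmer element a pair of symmetric matrices $(A,B)$. The matrix $A$ is integral, of determinant about $d$. The matrix $B$ is integral apart from a term of rank 1 with denominator $e$. We show that the number of nontrivial orbits with $d\asymp D$ and $e\asymp E$, away from the cusp, is
\[ \ll X^{n+1}(\log 2D)^{-1/2-\eta}(\log 2E)^{-1/2}. \]
The two exponents $1/2$ come from local solubility on the Jacobian. The additional exponent $\eta>0$ comes from local solubility on the curve. Summing over the dyadic ranges with $DE\asymp X$ gives $O(X^{n+1}(\log X)^{-\eta})$. In the cusp, the entries of $B$ are confined to intervals of length less than 1, and we obtain the necessary saving by counting rational points near a parabola.

The argument applies equally to the curves $[2^k]^{-1}C_f\subset J_f$, and this proves Theorem \ref{thm_selmer}. We then prove a density 1 form of the Lang--Silverman conjecture for our family: nonzero points $Q\in J_f(\Q)$ satisfy $\hat h(Q)\gg\log\Ht(f)$. Divisibility by $2^k$ multiplies this bound by $4^k$, and Theorem \ref{thm_height} follows.

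\paragraph{Relation to existing results.} The bounds of Poonen--Stoll, and those of Bhargava \cite{Bha} for 2-Selmer sets in even degree, approach 100\% only as the genus grows. The density 1 height bounds of Laga and Thorne \cite{LT1,LT2,LT3} hold in each genus, but with a fixed multiple of $\log\Ht(f)$. We know of no earlier result like Theorem \ref{thm_height} or \ref{thm_selmer} for a family containing all odd hyperelliptic curves of a given genus.

The ordering does matter. The monic family contains the same curves as ours, counted in a different order. Since our proof needs the prime factors of $a_0$, it does not settle the Poonen--Stoll conjecture in its original ordering, and it does not imply the results of \cite{LT1}.

Several of our tools come from earlier work. The correspondence between pairs of symmetric matrices and ideal classes is due to Wood \cite{Woo}, and the integral pairs of odd size (our case $e=1$) were counted by Ho, Shankar and Varma \cite{HSV}. A rank 1 condition modulo a leading coefficient is central to the work of Bhargava, Shankar and Swaminathan \cite{BSS}. Swaminathan \cite{Swa} used the primes dividing a leading coefficient to obstruct primitive solutions of $y^2=F(x,z)$ in large odd degree. Our use of the large sieve to gain a fractional power of a logarithm follows Serre \cite{Ser90}. The reduction covariant is taken from \cite{Tho,LT1}, and the device of writing a rational point as $2^kQ$ and studying the Selmer class of $Q$ from \cite[\S6]{PS}. For monic polynomials, a density 1 Lang--Silverman bound with an explicit constant is proved in \cite{LT2}.

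\paragraph{Structure of this paper.} Section \ref{sec_prelim} collects facts about descent, pairs of bilinear forms and integral models. In \S\ref{sec_family} we discard a small set of polynomials. In \S\ref{sec_orbits} we find the local obstruction and construct integral orbits. These are counted in \S\ref{sec_count}, where Theorem \ref{thm_selmer} and Corollary \ref{cor_uncond} are proved. Section \ref{sec_heights} treats canonical heights and proves Theorem \ref{thm_height}.

\section{Preliminaries}\label{sec_prelim}

We write $\Delta=\Delta(f)$ for the discriminant, a form of degree $2n-2$ in $a_0,\dots,a_n$. Let $\mathcal S\subset\mathbb A^{n+1}_\Q$ be the locus $a_0\Delta\neq0$, and let $\cJ\to\mathcal S$ be the family of Jacobians.

\subsection{The descent map}

Let $L$ be a field of characteristic 0 and let $f\in\mathcal S(L)$. Put $K_f=L[x]/(f)$, and let $\theta$ be the image of $x$. We use the same notation for separable polynomials over finite fields. By \cite{Sch}, applied to the monic polynomial $a_0^{n-1}f(x/a_0)$, the group $H^1(L,J_f[2])$ is the subgroup of $K_f^\times/K_f^{\times2}$ of classes of square norm. The Kummer map $\partial:J_f(L)\to K_f^\times/K_f^{\times2}$ has kernel $2J_f(L)$ and satisfies
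\begin{equation}\label{eq_descent}
\partial\Big(\sum_i m_i(P_i-P_\infty)\Big)=\prod_i\big(a_0(x(P_i)-\theta)\big)^{m_i}
\end{equation}
whenever $\sum m_iP_i$ is an $L$-rational divisor avoiding the Weierstrass points.

\begin{definition}
For $f\in\mathcal S(\Q)$ and $k\geq0$, let $\Sigma_k(f)$ be the set of $\delta\in H^1(\Q,J_f[2])$ with the following property: for every prime $p$, there is $Q_p\in J_f(\Q_p)$ with $\partial(Q_p)=\delta$ and $2^kQ_p\in C_f(\Q_p)$.
\end{definition}

The set $\Sigma_0(f)$ contains the 2-Selmer set of $C_f$.

\subsection{Pairs of forms and the reduction covariant}\label{subsec_forms}

Let $f\in\mathcal S(\Q)$ be irreducible, let $\delta\in K_f^\times$ have square norm, and let $e\in\Q^\times$. Define symmetric bilinear forms on the $\Q$-vector space $K_f$ by
\begin{equation}\label{eq_forms}
A(v,w)=\tr\frac{e\delta vw}{f'(\theta)},\qquad B(v,w)=A(\theta v,w).
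\end{equation}
Their Gram matrices in any basis satisfy $\det A\neq0$ and $\det(xA-B)=\det(A)f(x)/a_0$.

\begin{lemma}\label{lem_distinguished}
The only linear automorphisms of $K_f$ preserving $A$ and $B$ are $\pm1$. If $A$ and $B$ have a common isotropic subspace of dimension $g$, then $\delta$ is a square.
\end{lemma}

\begin{proof}
This is well known (compare \cite{BG}). An automorphism of the pair commutes with $\theta$, so it is multiplication by an element of the field $K_f$. The square of this element is 1.

Let $V$ be a common isotropic subspace of dimension $g$, and let $V^\perp$ be its orthogonal complement for $A$. Then $\theta V\subset V^\perp$ and $\dim V^\perp/V=1$. Requiring successively that $\theta v,\dots,\theta^{g-1}v$ lie in $V$ therefore imposes at most $g-1$ linear conditions on $v\in V$. For a nonzero solution $v$ we have $\tr(\delta v^2\theta^j/f'(\theta))=0$ for $0\leq j\leq n-2$. Euler's identities $\tr(\theta^j/f'(\theta))=0$ hold in the same range, so $\delta v^2\in\Q^\times$. Its norm is a square and $n$ is odd, so it is a square.
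\end{proof}

The \emph{reduction covariant} of the pair is the Euclidean norm on $K_f\otimes\R$ given by
\[ |v|^2=\sum_{\sigma:K_f\to\mathbb C}\big|\sigma(e\delta v^2/f'(\theta))\big|. \]
Working in each real or complex factor, and using Cauchy--Schwarz, we see that every lattice $\Lambda\subset K_f$ has covolume $|\det(A|_\Lambda)|^{1/2}$, and that
\begin{equation}\label{eq_covariant}
|A(v,w)|\leq|v||w|,\qquad |B(v,w)|\leq\max_\sigma|\sigma\theta|\cdot|v||w|.
\end{equation}

\subsection{Integral models}\label{subsec_models}

Let $p$ be odd, and let $f\in\Z_p[x]$ have $v_p(a_0\Delta)\leq1$. Let $\cW$ be the double cover of $\mathbb P^1_{\Z_p}$ with charts
\[ y^2=f(x),\qquad w^2=z^{n+1}f(1/z)\qquad(z=1/x,\ w=z^{g+1}y). \]
Its special fibre is geometrically integral, and is smooth apart from at most one node. If $p\nmid a_0$, then $\cW$ is regular.

Suppose that $p\mid a_0$. Then $\bar f$ is separable of degree $2g$, and Hensel's lemma gives
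\begin{equation}\label{eq_hensel}
f(x)=(a_0x+u)F(x),\qquad K_f=\Q_p\times K_F.
\end{equation}
Here $u\in\Z_p^\times$, and $F\in\Z_p[x]$ is monic of degree $2g$ with separable reduction. The algebra $K_F$ is unramified over $\Q_p$. The second chart has equation $w^2=z(a_0+uz)\cdot z^{2g}F(1/z)$, and the last factor equals 1 at $z=0$.

Blowing up $(a_0,z,w)$ gives a regular model $\mathcal C$ with reduced special fibre $C'\cup\Gamma$. Here $C'$ is the smooth projective curve $y^2=\bar f(x)$, of genus $g-1$. The component $\Gamma$ is the smooth conic $w^2=z(t+\bar uz)$, with homogeneous coordinates $[t:z:w]=[a_0:z:w]$. The two components meet transversally in the divisor $\mathfrak m$ of degree 2 at infinity on $C'$, which is the divisor $t=0$ on $\Gamma$.

In all cases, $\cG=\Pic^0_{\cW/\Z_p}$ is the identity component of the N\'eron model of $J_f$. The geometric component group is trivial if $p\nmid a_0$, and has order 2 if $p\mid a_0$; see \cite[\S\S9.6--9.7]{BLR}.

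\section{A density 1 family}\label{sec_family}

For $Z\geq2$, let $\cF_Z(X)$ be the set of $f\in\cF(X)$ such that:
\begin{enumerate}
\item[(F1)] $f$ has Galois group $S_n$, and $J_f(\Q)$ is torsion-free;
\item[(F2)] $|a_0|\geq X/Z$ and $|\Delta|\geq X^{2n-2}/Z$;
\item[(F3)] every integer whose square divides $a_0\Delta$ is at most $Z$.
\end{enumerate}
For such $f$, the complex roots have absolute value at most $Z+1$, and \S\ref{subsec_models} applies at every $p>Z$. Moreover $J_f[2]$ is an irreducible Galois module, so $J_f$ is simple over $\Q$.

\begin{proposition}\label{prop_family}
We have $\displaystyle\lim_{Z\to\infty}\liminf_{X\to\infty}\#\cF_Z(X)/\#\cF(X)=1$.
\end{proposition}

\begin{proof}
We have $\#\cF(X)\sim(2X)^{n+1}$. The density of the failure of (F2) tends to 0 with $1/Z$, since the real hypersurface $a_0\Delta=0$ has measure zero.

For (F3) we use the tail estimate of Bhargava, Shankar and Wang \cite[Theorem 5]{BSW}. It shows that $o(X^{n+1})$ elements of $\cF(X)$ have $p^2\mid\Delta$ for some prime $p>X^{1/2}$. For each $p\leq X^{1/2}$, counting residue classes shows that $O(X^{n+1}/p^2)$ elements have $p^2\mid\Delta$. The same bound holds for the conditions $p^2\mid a_0$ and $p\mid\gcd(a_0,\Delta)$, which force $p\leq X$. Thus the $f$ with $p^2\mid a_0\Delta$ for some $p>Y$ have upper density $O(1/Y)$. For each $p\leq Y$, the density of $\{v_p(a_0\Delta)\geq j\}$ tends to 0 as $j\to\infty$. This deals with (F3).

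Thin sets have density zero \cite[\S13.1]{Ser}. So 100\% of $f$ have Galois group $S_n$, and then $J_f(\Q)[2]=0$. Let $l$ be an odd prime. The finite \'etale cover $\cJ[l]-\{0\}\to\mathcal S$ has no section. Indeed, evaluating a section at all the polynomials $tf$, for fixed $f$ and $t\in\Q^\times$, would make every quadratic character occur in $J_f[l]$. Hence the $f$ with $J_f(\Q)[l]\neq0$ form a thin set. If $p\nmid a_0\Delta$ for some odd $p\leq Y$, then reduction modulo $p$ bounds the possible $l$ in terms of $Y$. The density of the $f$ with no such $p$ tends to 0 as $Y\to\infty$. So (F1) holds for 100\% of $f$.
\end{proof}

In \S\S\ref{sec_orbits}--\ref{sec_count} we fix $k\geq0$ and $Z\geq2$. Implied constants there may depend on $g$, $k$ and $Z$.

\section{Classification and construction of orbits}\label{sec_orbits}

\subsection{Descent at a prime dividing the leading coefficient}

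\begin{definition}
Let $p$ be odd, and let $\bar f\in\F_p[x]$ be separable of degree $2g$. We call $\bar f$ \emph{special} if it splits into linear factors and the Jacobian $J'$ of $y^2=\bar f(x)$ has all its $2^{k+1}$-torsion defined over $\F_p$.

For $\beta\in K_{\bar f}^\times/K_{\bar f}^{\times2}$, we call $(\bar f,\beta)$ \emph{admissible} if $\beta$ has square norm and, when $\bar f$ is special, $\beta$ is represented by an element of $\F_p^\times$.
\end{definition}

\begin{proposition}\label{prop_local}
Let $p$ be odd, and let $f\in\Z_p[x]$ have $v_p(a_0)=1$ and $v_p(\Delta)=0$. Let $Q\in J_f(\Q_p)$. In the decomposition \eqref{eq_hensel}, there is a unit $\beta\in\Z_p[x]/(F)$ such that exactly one of the following holds:
\[ \partial(Q)=(1,\beta)\quad\text{(the even case)},\qquad\partial(Q)=(u,a_0\beta)\quad\text{(the odd case)}. \]
In the even case, if $2^kQ\in C_f(\Q_p)$, then $(\bar f,\bar\beta)$ is admissible.
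\end{proposition}

\begin{proof}
The surjection $\Pic(\mathcal C)\to\Pic(C_f)$ has kernel generated by $\cO(\Gamma)$. Restriction to $C'$ therefore defines a homomorphism
\[ \operatorname{red}:J_f(\Q_p)\to\Pic(C')/\Z\mathfrak m. \]
The classes of even degree in the target form a copy of $J'(\F_p)$. On $C'$ we also have the descent homomorphism for curves of even degree \cite[\S5]{PSc},
\[ \mu:\Pic(C')/\Z\mathfrak m\to K_{\bar f}^\times/\F_p^\times K_{\bar f}^{\times2}. \]
It is obtained by evaluating $x-\theta$ on divisors that avoid $\mathfrak m$ and $y=0$. It is well defined by Weil reciprocity, and because a fibre of $x$ is sent to a square.

Extend $Q$ to a line bundle on $\mathcal C$. Choose a rational section that generates this bundle at the points of $\mathfrak m$, the points $y=0$ of $C'$, and the points $w=0$ of $\Gamma$. The divisor of the section is horizontal. Its generic fibre $\sum m_iP_i$ represents $Q$, avoids the Weierstrass points, and has geometric points of two types:
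\begin{enumerate}
\item[I.] $x(P_i)$ is integral and $F(x(P_i))$ is a unit;
\item[II.] $a_0x(P_i)$ is a unit.
\end{enumerate}
Each type forms a Galois-stable divisor. The part of type I reduces to a representative of $\operatorname{red}(Q)$. Let $m$ be its degree.

We evaluate \eqref{eq_descent}. In the factor $\Q_p$ we have $a_0(x-\theta)=a_0x+u$. The points of type I contribute $u^m$ modulo squares. At a point of type II we have $a_0x+u=y^2/F(x)$, and $F(x)/x^{2g}$ reduces to 1. These points therefore contribute a square.

In the factor $K_F$, the points of type I contribute $a_0^m$ times a unit whose reduction represents $\mu(\operatorname{red}(Q))$. At a point of type II, the unit $a_0(x-\theta)$ has the same reduction as $a_0x$. So these points contribute an element of $\Z_p^\times$ times a square. Altogether
\[ \partial(Q)=(u^m,a_0^m\beta),\qquad\text{where $\bar\beta$ represents }\mu(\operatorname{red}(Q)). \]
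This proves the first assertion, since the two cases have different valuations in $K_F$.

Suppose that $m$ is even. Then $\bar\beta$ has square norm, because $\partial(Q)$ does. Suppose also that $P=2^kQ$ lies on $C_f$. The section of $\mathcal C$ through $P$ meets exactly one component of the special fibre, and the section through $P_\infty$ meets $\Gamma$. Hence $\operatorname{red}(P)$ is either zero or of odd degree. As $\operatorname{red}(P)=2^k\operatorname{red}(Q)$ has even degree, it is zero. If $\bar f$ is special, then
\[ \operatorname{red}(Q)\in J'[2^k]\subset2J'(\F_p). \]
So $\mu(\operatorname{red}(Q))=1$, as required.
\end{proof}

\begin{lemma}\label{lem_special}
There are a number field $L$ and a constant $c>0$ such that, for every sufficiently large prime $p$ that splits completely in $L$, there are at least $cp^n$ special polynomials over $\F_p$.
\end{lemma}

\begin{proof}
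The separable polynomials of degree $2g$ form an open subscheme of $\mathbb A^n_{\Z[1/2]}$. Consider its finite \'etale cover that classifies an ordering of the roots and a basis of $J'[2^{k+1}]$. Let $L$ be a field of definition of one geometric component of the generic fibre of this cover. For large $p$ split in $L$, the Lang--Weil estimate gives at least $p^n/2$ points over $\F_p$. Their images are special, and the degree of the cover is independent of $p$.
\end{proof}

\subsection{Orbits over finite fields}

Let $p$ be odd, and let $\bar F\in\F_p[x]$ be monic and separable of degree $2g$. For $\gamma\in\F_p^\times$ and $\beta\in K_{\bar F}^\times$, let $\Pi(\bar F,\gamma,\beta)$ be the following pair of forms on $\F_p\oplus K_{\bar F}$:
\[ \Big(\langle0\rangle\perp\tr\frac{-\gamma\beta vw}{\bar F'(\theta)},\quad\langle\gamma\rangle\perp\tr\frac{-\gamma\beta\theta vw}{\bar F'(\theta)}\Big). \]
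The first summand is the radical of the first form, and the second summand is its orthogonal complement for the second form. An isomorphism between two such pairs therefore preserves the summands, and it is $K_{\bar F}$-linear on the second. Thus, for fixed $\bar F$, the isomorphism classes correspond exactly to the square classes of $\gamma$ and $\beta$. Each pair has $2\cdot\#(K_{\bar F}^\times/K_{\bar F}^{\times2})$ automorphisms.

For $\nu\in\F_p^\times$, let $\Omega_p(\nu)$ be the set of pairs $(A,B)$ of symmetric $n\times n$ matrices over $\F_p$ such that:
\begin{itemize}
\item $\bar f=\nu\det(xA-B)$ is separable of degree $2g$;
\item $(A,B)\cong\Pi(\bar F,\gamma,\beta)$, where $\bar F$ is the monic scalar multiple of $\bar f$, and $(\bar f,\beta)$ is \emph{not} admissible.
\end{itemize}

\begin{proposition}\label{prop_density}
The density $\rho_p=\#\Omega_p(\nu)/p^{n(n+1)}$ does not depend on $\nu$, and $\rho_p\ll1/p$. There is $\eta=\eta(g,k)\in(0,1/2)$ such that, for $Y\geq3$,
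\[ \sum_{2<p\leq Y}\rho_p\geq(\tfrac12+\eta)\log\log Y-O(1). \]
\end{proposition}

\begin{proof}
Fix $\bar F$ and the class of $\beta$, and put $I=\#(K_{\bar F}^\times/K_{\bar F}^{\times2})$. The two classes of $\gamma$ together account for $\#\GL_n(\F_p)/I$ pairs of matrices. Each has $\det(xA-B)=c\bar F$ for some $c\in\F_p^\times$. Changes of basis multiply $c$ by arbitrary squares. Scaling the pair by a nonsquare preserves $\beta$ and multiplies $c$ by a nonsquare, since $n$ is odd. So all values of $c$ occur equally often, and each $(\bar f,\beta)$ arises from exactly $\#\SL_n(\F_p)/I$ pairs.

There are $p^n(1+O(1/p))$ choices of $\bar f$. For each, half of the classes $\beta$ have nonsquare norm. If $\bar f$ is special, then just 2 of its $2^{2g}$ classes are admissible. Writing $\sigma_pp^n$ for the number of special polynomials, we obtain
\[ \rho_p=\frac1p\Big(\frac12+\Big(\frac12-2^{1-2g}\Big)\sigma_p\Big)+O(p^{-2}). \]
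The coefficient of $\sigma_p$ is positive because $g\geq2$. Now apply Lemma \ref{lem_special} and the Chebotarev density theorem.
\end{proof}

\subsection{Integral orbits}

\begin{proposition}\label{prop_integral}
There is a finite set $\mathcal N\subset\Q^\times$, depending only on $g$ and $Z$ and consisting of units at all $p>Z$, with the following property. Let $f\in\cF_Z(X)$, and let $\delta\in K_f^\times$ represent a nontrivial element of $\Sigma_k(f)$. Then there are an integer $e\geq1$ and a lattice $\Lambda\subset K_f$ such that, in every basis of $\Lambda$, the Gram matrices of \eqref{eq_forms} and the number $\nu=a_0/\det A$ satisfy:
\begin{enumerate}
\item[(T1)] $e$ is squarefree, its prime factors exceed $Z$, and $\nu/e\in\mathcal N$;
\item[(T2)] $A$ is integral, with nonzero determinant prime to $e$, and there is $b\in(\Z/e\Z)^n$, nonzero modulo each prime factor of $e$, such that $B_{ij}\in-b_ib_j/e+\Z$ for all $i,j$;
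\item[(T3)] $\det(xA-B)$ is irreducible over $\Q$, and $A,B$ have no common isotropic $\Q$-subspace of dimension $g$;
\item[(T4)] $(A,B)\bmod p\notin\Omega_p(\nu)$ for every prime $p>Z$ not dividing $e$.
\end{enumerate}
Moreover, $f=\nu\det(xA-B)$.
\end{proposition}

\begin{proof}
Among the primes $p>Z$ dividing $a_0$, let $d$ be the product of those at which $\delta$ is even in the sense of Proposition \ref{prop_local}. Let $e$ be the product of the others. We specify $\Lambda_p=\Lambda\otimes\Z_p$ for each $p$. Multiplying $\delta$ by a square does not change the isomorphism class of the pair of forms, so locally we may use any representative of its class.

\emph{Suppose that $p>Z$ and $p\nmid a_0$.} The N\'eron model has connected special fibre, so each point of $J_f(\Q_p)$ becomes divisible by 2 over an unramified extension. Hence $\delta$ has even valuation at each prime above $p$, and we may take it to be a unit. The order $\Z_p[\theta]$ is maximal since $v_p(\Delta)\leq1$, and its different is generated by $f'(\theta)$. On $\Lambda_p=\Z_p[\theta]$, the form $A$ is unimodular and $B$ is integral. For almost all $p$, no change of representative is needed.

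\emph{Suppose that $p\mid de$.} In the first factor of \eqref{eq_hensel} we have $\theta=-u/a_0$, and $f'(\theta)=a_0F(-u/a_0)$ is $a_0$ times a square. If $\delta_1$ is the first component of $\delta$, the pair of forms on this factor is therefore isomorphic to
\[ \big(\langle ea_0\delta_1\rangle,\ \langle-eu\delta_1\rangle\big). \]
In the second factor, $f'(\theta)=(a_0\theta+u)F'(\theta)$ is a unit.

If $p\mid d$, take $\delta=(1,\beta)$. On the first factor use a lattice with Gram matrices $(ea_0,-eu)$, and on the second use $\Z_p[x]/(F)$. Both forms are integral, $v_p(\det A)=1$, and the reduction of the pair is isomorphic to $\Pi(\bar F,-\bar e\bar u,\bar\beta)$. Since $(\bar f,\bar\beta)$ is admissible by Proposition \ref{prop_local}, condition (T4) holds at $p$.

If $p\mid e$, take $\delta=(u,a_0\beta)$. The first factor has a lattice with Gram matrices $(a_0/(eu),-1/e)$. On the second factor use $p^{-1}\cdot\Z_p[x]/(F)$, on which $A$ is unimodular and $B$ is integral. Then $A$ is unimodular on $\Lambda_p$, and $B+(b\otimes b)/e$ is integral, where $b:\Lambda_p\to\Z_p$ is the first coordinate.

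\emph{Suppose that $p\leq Z$.} The element $a_0\theta$ is integral, with discriminant $a_0^{(n-1)(n-2)}\Delta$. By (F3), the different of $K_f$ and the element $f'(\theta)$ have valuation $O(1)$ at each prime above $p$. Take $\delta$ to have valuations in $\{0,1\}$, and let $\Lambda_p$ be $p^j$ times the maximal order. For a suitable $j=O(1)$, both forms are integral and $v_p(\det A)=O(1)$.

These local lattices determine $\Lambda$. The numbers $\det(A)/d$ and $a_0/(de)$ are nonzero integers of size $O(1)$ with no prime factor exceeding $Z$. This gives (T1). The Chinese remainder theorem gives (T2), and Lemma \ref{lem_distinguished} gives (T3). Finally, (T4) is automatic when $p\nmid d$, since every pair in $\Omega_p(\nu)$ has singular first matrix.
\end{proof}

\section{Counting orbits}\label{sec_count}

The aim of this section is the following result.

\begin{theorem}\label{thm_count}
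We have $\#\{f\in\cF_Z(X):\Sigma_k(f)\neq\{1\}\}=o(X^{n+1})$.
\end{theorem}

\subsection{Reduction to boxes}

Fix a large constant $c_0=c_0(g,Z)$. To a sequence of integers $\ell=(\ell_1\leq\dots\leq\ell_n)$ we attach the numbers
\[ \lambda_i=2^{\ell_i},\qquad D=\prod_i\lambda_i^2,\qquad E=c_0X/D,\qquad\tau=\lambda_n/\lambda_1. \]
Let $\cT(\ell)$ be the set of tuples $(e,\nu,A,B)$, with $A,B$ symmetric, that satisfy (T1)--(T4) and
\[ 1\leq e\leq E,\qquad|A_{ij}|\leq\lambda_i\lambda_j,\qquad|B_{ij}|\leq\lambda_i\lambda_j. \]
We consider only those $\ell$ for which this set is nonempty. Then $E\geq1$. Also $D\geq1$, because some term in the expansion of $\det A$ is a nonzero integer. Put
\[ N(\ell)=\#\cT(\ell)\cdot\prod_{i<j}\lambda_i/\lambda_j. \]

\begin{lemma}\label{lem_boxes}
The number of $f\in\cF_Z(X)$ with $\Sigma_k(f)\neq\{1\}$ is at most $\sum_\ell N(\ell)$.
\end{lemma}

\begin{proof}
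Given such an $f$, take $e$ and $\Lambda$ from Proposition \ref{prop_integral}, and give $\Lambda$ the norm of \S\ref{subsec_forms}. By Minkowski reduction, $\Lambda$ has a basis with $|v_1|\leq\dots\leq|v_n|$ and $\prod|v_i|^2\asymp|\det A|$. By (T1) we have $|\det A|\ll X/e$. Let $\lambda_i$ be the least integral power of 2 that is at least $n(Z+1)^{1/2}|v_i|$. Then $e\leq E$ if $c_0$ is large enough.

Consider the $\prod_{i<j}\lambda_j/\lambda_i$ bases
\[ v_j'=v_j+\sum_{i<j}m_{ij}v_i,\qquad m_{ij}\in\Z,\quad0\leq m_{ij}<\lambda_j/\lambda_i. \]
They satisfy $|v_j'|\leq(Z+1)^{-1/2}\lambda_j$, so by \eqref{eq_covariant} each gives an element of $\cT(\ell)$. These elements are distinct by Lemma \ref{lem_distinguished}, and each of them determines $f$.
\end{proof}

\subsection{A neighbourhood of the cusp}

In this subsection $\|x\|$ denotes the distance from $x$ to $\Z$.

\begin{lemma}\label{lem_parabola}
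Let $a\geq1$ be an integer, let $0<\xi\leq1/4$, and let $R\geq1$. The number of pairs of integers $(q,y)$ with
\[ 1<q\leq R,\qquad1\leq y\leq q,\qquad\gcd(q,2ay)=1,\qquad\|ay^2/q\|\leq\xi \]
is $O(a^{1/2}R^2\xi^{3/4})$. Every such pair has $q\xi\geq1$.
\end{lemma}

\begin{proof}
We have $ay^2\equiv c\pmod q$ for an integer $c$ with $1\leq|c|\leq q\xi$. This gives the last assertion.

Suppose first that $R\leq\xi^{-3}$. There are at most $2R^2\xi$ choices of $(y,c)$. If $ay^2\neq c$, the divisor bound leaves $\ll(aR^2)^{1/24}\leq a^{1/2}\xi^{-1/4}$ choices of $q$. If $ay^2=c$, then $y\leq R\xi$, which leaves at most $R^2\xi$ pairs $(q,y)$.

Now suppose that $R>\xi^{-3}$, and put $H=\lfloor1/(2\xi)\rfloor$. By the Fej\'er kernel, the number of $y$ for a given $q$ is
\[ \ll\frac1H\sum_{|j|<H}\Big|\sum_{y\bmod q}\exp(2\pi i\,jay^2/q)\Big|\ll q\xi+(q/\xi)^{1/2}\ll R\xi. \]
Here we used that the inner sum has absolute value $(q\gcd(j,q))^{1/2}$. Sum over $q$.
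\end{proof}

\begin{proposition}\label{prop_cusp}
For every $\ell$, we have $N(\ell)\ll X^{n+1}\tau^{-1/4}$.
\end{proposition}

\begin{proof}
For an integer $t\geq1$, let $\epsilon_i(t)$ be $1$ if $\ell_i\geq t$, be $-1$ if $\ell_i\leq-t$, and be $0$ otherwise. Let $n_t^\pm$ be the number of $i$ with $\epsilon_i(t)=\pm1$, and put $s_t=n_t^+-n_t^-$. Then
\begin{equation}\label{eq_block}
\lambda_i\lambda_j<1\qquad\text{whenever }i\leq n_t^-\text{ and }j\leq n-n_t^+.
\end{equation}
The nonsingular integral matrix $A$ vanishes on this block. Hence $s_t\geq0$, and so $n_t^-\leq g$.

\emph{Counting the matrices.} Fix $e$ and $b$. There are $O(1)$ choices of $\nu$, and each entry of $A$ or $B$ lies in a prescribed coset of $\Z$. The contribution of $(e,b)$ to $N(\ell)$ is therefore $O(W)$, where
\[ W=\prod_{i\leq j}\max(1,\lambda_i\lambda_j)^2\prod_{i<j}\lambda_i/\lambda_j. \]
We use the identities
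\[ 2\max(x,0)=x+|x|,\qquad|\ell_i+\ell_j|-|\ell_i-\ell_j|=2\sum_t\epsilon_i(t)\epsilon_j(t),\qquad\sum_i\ell_i=\sum_ts_t. \]
They give $\log_2W=\sum_t\big((n+1)s_t+s_t^2+n_t^++n_t^-\big)$. Since $\log_2D=2\sum_ts_t$, we get
\begin{equation}\label{eq_W}
\log_2(W/D^{n+1})=\sum_{t\geq1}\big(2n_t^--s_t(n-s_t)\big).
\end{equation}

\emph{Counting the pairs $(e,b)$.} Let $r$ be the least index with $b_r\neq0$ in $\Z/e\Z$, and put $U=\max(0,-\ell_r)$. If $e=1$, put $r=n+1$ and $U=0$. We treat each value of $r$ separately, and assume that it occurs. We claim that the number of pairs $(e,b)$ that occur with this value of $r$ is
\begin{equation}\label{eq_eb}
\ll E^{n+1}\prod_{t=1}^U2^{1/2-(n-s_t)}.
\end{equation}
This is clear if $U=0$. Otherwise put $\xi=\lambda_r^2=4^{-U}$, and write $e=aq$ and $b_r=ay$, where $a=\gcd(b_r,e)$ and $1\leq y<q$. As $e$ is odd and squarefree, we have $\gcd(q,2ay)=1$. The bound on $B_{rr}$ gives $\|ay^2/q\|\leq\xi$. By Lemma \ref{lem_parabola}, we have $q\xi\geq1$, and the number of choices of $(e,b_r)$ is
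\[ \ll\sum_aa^{1/2}(E/a)^2\xi^{3/4}\ll E^2\xi^{3/4}. \]
For $j<r$ there is one choice of $b_j$, and $1\leq E\xi$. For $j>r$, the bound on $B_{rj}$ gives $\|yb_j/q\|\leq\lambda_r\lambda_j$. Since $y$ is invertible modulo $q$ and $q\lambda_r\lambda_j\geq1$, there are $O(E\min(1,\lambda_r\lambda_j))$ choices of $b_j$. The total is
\[ \ll E^{n+1}2^{U/2}\cdot\xi^r\prod_{j>r}\min(1,\lambda_r\lambda_j). \]
The sum $\sum_{t\leq U}(1-\epsilon_j(t))$ equals $2U$ for $j\leq r$, and equals $\max(U-\ell_j,0)$ for $j>r$. Summing over $j$ proves \eqref{eq_eb}.

\emph{Comparing exponents.} By \eqref{eq_W} and \eqref{eq_eb}, this value of $r$ contributes $O(X^{n+1}\prod_t2^{\phi_t})$ to $N(\ell)$, where
\[ \phi_t=\begin{cases}2n_t^--(s_t+1)(n-s_t)+\frac12&\text{if }t\leq U,\\ 2n_t^--s_t(n-s_t)&\text{if }t>U.\end{cases} \]
Call $t$ \emph{inactive} if $(n_t^+,n_t^-)$ is $(0,0)$ or $(n,0)$, and \emph{active} otherwise. If $t\leq U$, then $n_t^-\geq1$, so $t$ is active and $0\leq s_t\leq n-1$. It follows that $\phi_t\leq2g-n+\frac12=-\frac12$. Every inactive $t$ has $\phi_t=0$.

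Suppose that $t>U$ is active. Then $n_t^-<r$, so the first $n_t^-$ rows of $B$ are integral. Thus $B$, like $A$, vanishes on the block \eqref{eq_block}. If $s_t=0$, then $\det(xA-B)$ has a factor of degree $n_t^-$, with $0<n_t^-<n$. If $n_t^-=g$, then the first $g$ basis vectors span a common isotropic subspace. Both are excluded by (T3). Hence $1\leq s_t\leq n-1$ and $n_t^-\leq g-1$, which gives $\phi_t\leq2g-2-(n-1)=-2$.

So $\phi_t\leq-\frac12$ for every active $t$. The number of active $t$ is $\max_i|\ell_i|-\max(\ell_1,0)$, which is at least $(\ell_n-\ell_1)/2$. The proposition follows.
\end{proof}

\subsection{The sieve}

\begin{proposition}\label{prop_sieve}
For every $\ell$, we have
\begin{equation}\label{eq_trivial}
\#\cT(\ell)\ll E^{n+1}(\log2E)^{-1/2}\prod_{i\leq j}\max(1,\lambda_i\lambda_j)^2.
\end{equation}
If $\tau\leq D^{1/(4n)}$, then
\begin{equation}\label{eq_sieved}
N(\ell)\ll X^{n+1}\tau^{-1}(\log2D)^{-1/2-\eta}(\log2E)^{-1/2}.
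\end{equation}
\end{proposition}

\begin{proof}
Let $\omega(e)$ be the number of prime factors of $e$. The $2^{\omega(e)}$ square roots of 1 modulo $e$ act freely on the vectors $b$ allowed in (T2), and they do not change the products $b_ib_j$. The number of choices of $e$, $\nu$ and the class of $B$ modulo integral matrices is therefore
\begin{equation}\label{eq_half}
\ll\sum_{e\leq E}e^n2^{-\omega(e)}\ll E^{n+1}(\log2E)^{-1/2}.
\end{equation}
This proves \eqref{eq_trivial}.

Now suppose that $\tau\leq z:=D^{1/(4n)}$. Then $\lambda_1\geq D^{1/(2n)}/\tau\geq z$. Fix one of the choices counted in \eqref{eq_half}, and a representative $B_0$ of the class of $B$. The pair $(A,B-B_0)$ is an integral point in a box of volume $\asymp D^{n+1}$, all of whose sides have length at least $z^2$.

For each prime $p>Z$, this point avoids a fixed set of residue classes of density $\rho_p$. If $p\nmid e$, this set is a translate of $\Omega_p(\nu)$, by (T4). If $p\mid e$, we may take $\Omega_p(1)$, since $A$ is invertible modulo $p$. Cover the box by cubes of side $z^2$. The large sieve \cite[\S12.1]{Ser} shows that there are $O(D^{n+1}/G(z))$ such points, where
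\[ G(z)=\sum_{q\leq z}\ \prod_{p\mid q}\frac{\rho_p}{1-\rho_p} \]
and $q$ runs over the squarefree integers whose prime factors exceed $Z$.

To estimate $G(z)$, give the same weights to all squarefree $q$ whose prime factors lie in $(Z,z^c]$. The total weight is $\prod_{Z<p\leq z^c}(1-\rho_p)^{-1}$. The weighted mean of $\log q$ is $\sum_{Z<p\leq z^c}\rho_p\log p\ll c\log z$. For a small fixed $c>0$, Markov's inequality puts at least half of the weight on $q\leq z$. Proposition \ref{prop_density} now gives $G(z)\gg(\log2D)^{1/2+\eta}$. Combining this with \eqref{eq_half} and the inequality $\prod_{i<j}\lambda_i/\lambda_j\leq\tau^{-1}$ proves \eqref{eq_sieved}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_selmer}}

\begin{proof}[Proof of Theorem \ref{thm_count}]
Fix $T\geq1$. We divide the sum in Lemma \ref{lem_boxes} into three parts.

First take the $\ell$ with $\tau\leq D^{1/(4n)}$. For given $D$ and $\tau=2^j$ there are $O((1+j)^n)$ sequences $\ell$. So by \eqref{eq_sieved} this part is
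\[ \ll X^{n+1}\sum_{\substack{1\leq D\leq c_0X\\ D\text{ a power of }4}}(\log2D)^{-1/2-\eta}\big(\log(2c_0X/D)\big)^{-1/2}\ll X^{n+1}(\log X)^{-\eta}. \]

Next take the $\ell$ with $\tau>D^{1/(4n)}$ and $\tau>T$. If $\tau=2^j$, then $1\leq D<2^{4nj}$, so every $\ell_i$ is $O(j)$. By Proposition \ref{prop_cusp} this part is
\[ \ll X^{n+1}\sum_{2^j>T}j^n2^{-j/4}\ll X^{n+1}T^{-1/5}. \]

The remaining $\ell$ have $D^{1/(4n)}<\tau\leq T$. They lie in a finite set that is independent of $X$. By \eqref{eq_trivial} they contribute $O_T(X^{n+1}(\log X)^{-1/2})$.

Let $X\to\infty$ and then $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_selmer}]
By Theorem \ref{thm_count} and Proposition \ref{prop_family}, the sets $\Sigma_0(f),\dots,\Sigma_{k-1}(f)$ are all trivial for 100\% of $f$. For such $f$, the 2-Selmer set is trivial. Suppose that $P\in C_f(\Q)$ equals $2^jQ$, with $Q\in J_f(\Q)$ and $0\leq j<k$. Then $\partial(Q)\in\Sigma_j(f)$, so $Q\in2J_f(\Q)$. By induction on $j$, we get $P\in2^kJ_f(\Q)$.
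\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_uncond}]
Take $Z$ larger than every prime in $S$. It suffices to treat $f\in\cF_Z(X)$ with $C_f(\Q)\subset2J_f(\Q)$, for large $X$. By (F2) and (F3), there is a prime $p>Z$ with $v_p(a_0)=1$ and $p\nmid\Delta$.

Let $(x_0,y_0)$ be an affine rational point of $C_f$. Then $a_0(x_0-\theta)$ is a square in the unramified algebra $K_F$ of \eqref{eq_hensel}. If $x_0\in\Z_p$, then $x_0-\theta$ is a unit in some factor of $K_F$, a contradiction. Hence $v_p(x_0)<0$, and $1+v_p(x_0)$ is even. So $x_0$ is neither an $S$-integer nor a square. Finally, the points at infinity of $y^2=f(x^2)$ are not rational, because $a_0$ is not a square.
\end{proof}

\section{Lower bounds for height functions}\label{sec_heights}

\subsection{The canonical height on $J_f$}

Let $\kappa=\cO((g-1)P_\infty)$, a theta characteristic on $C_f$. Let $\cL$ be the line bundle on $\cJ$ whose fibre at a line bundle $M$ of degree 0 is $\det R\Gamma(C_f,\kappa\otimes M)^{-1}$. Since $\kappa\otimes M$ has Euler characteristic 0, the bundle $\cL$ has a canonical section $\vartheta$. Its divisor is the symmetric theta divisor $\Theta$. We write $\hat h$ for the associated canonical height on each $J_f$.

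Put $m=\lceil g/2\rceil$. In the charts of \S\ref{subsec_models}, the sheaf $\kappa$ is the structure sheaf on the first chart. On the second, it is the free module over the polynomial ring in $z$ with basis
\begin{equation}\label{eq_kappa}
z^{1-m},\qquad z^{m+1}y.
\end{equation}
Thus $H^0(\kappa)$ has basis $1,x,\dots,x^{m-1}$, and $H^1(\kappa)$ has the \v Cech basis $y/x,\dots,y/x^m$. These bases give a generator $\varepsilon_f$ of
\[ \cL|_0=\det H^1(\kappa)\otimes\det H^0(\kappa)^{-1}, \]
and so they rigidify $\cL$ over $\mathcal S$. There is a unique isomorphism $[2]^*\cL\cong\cL^{\otimes4}$ respecting this rigidification.

For each place $v$ and each $f\in\mathcal S(\Q_v)$, there is a unique bounded metric $\|\cdot\|_v$ on $\cL$ over $J_f(\Q_v)$ that makes this isomorphism an isometry. It satisfies $\|\varepsilon_f\|_v=1$. For $f\in\mathcal S(\Q)$ and $Q\in J_f(\Q)$ not on $\Theta$, we have
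\begin{equation}\label{eq_decomp}
\hat h(Q)=-\sum_v\log\|\vartheta(Q)\|_v;
\end{equation}
see \cite[\S9.5]{BoG}.

\begin{lemma}\label{lem_theta}
If $f\in\cF_Z(X)$ and $Q\in2J_f(\Q)$ is not on $\Theta$, then $\hat h(Q)\geq\frac m2\log X-O_{g,Z}(1)$.
\end{lemma}

\begin{proof}
The part of $\cJ(\Q_v)$ above a compact subset of $\mathcal S(\Q_v)$ is compact. Tate's limit construction of the metric converges uniformly on it. So $\|\vartheta\|_v$ is continuous and bounded there. By (F3), this shows that the primes $p\leq Z$ contribute at least $-O_{g,Z}(1)$ to \eqref{eq_decomp}.

By (F2), the polynomial $f/X$ lies in a compact subset of $\mathcal S(\R)$ that depends only on $g$ and $Z$. Identify $C_f$ with $C_{f/X}$ over $\R$ by $y_f=X^{1/2}y_{f/X}$. This identifies the two pairs $(\cL,\vartheta)$, and it gives $\varepsilon_f=X^{m/2}\varepsilon_{f/X}$. The metric for $f$ is therefore $X^{-m/2}$ times the metric for $f/X$. Hence the real place contributes at least $\frac m2\log X-O_{g,Z}(1)$.

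It remains to show that $\|\vartheta(Q)\|_p\leq1$ for $p>Z$. The $\Z_p[z]$-module with basis \eqref{eq_kappa} is stable under multiplication by $w$, because
\[ w\cdot z^{1-m}=z^{g+1-2m}\cdot z^{m+1}y,\qquad w\cdot z^{m+1}y=z^{2m-g}\big(z^nf(1/z)\big)\cdot z^{1-m}. \]
So $\kappa$ extends to a coherent sheaf on $\cW$ that is flat over $\Z_p$, and whose cohomology groups are free on the bases given above. Taking the determinant of cohomology extends $\cL$ and $\vartheta$ to $\cG=\Pic^0_{\cW/\Z_p}$. The element $\varepsilon_f$ generates this extension along the zero section.

On the smooth scheme $\cG$, the divisor of the generic isomorphism $[2]^*\cL\cong\cL^{\otimes4}$ is a multiple of the irreducible special fibre. Restricting to the zero section shows that this multiple is 0. By uniqueness, the metric defined by this integral model agrees with $\|\cdot\|_p$ on the group $\cG(\Z_p)$. In particular $\|\vartheta\|_p\leq1$ there. The component group has order at most 2, so $Q\in\cG(\Z_p)$.
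\end{proof}

\begin{theorem}\label{thm_LS}
There is $c_1>0$, depending only on $g$, such that for all $f\in\cF_Z(X)$ and all nonzero $Q\in J_f(\Q)$,
\[ \hat h(Q)\geq c_1\log X-O_{g,Z}(1). \]
\end{theorem}

\begin{proof}
The scheme $\cJ$ is Noetherian, so the descending chain of closed subsets $\bigcap_{1\leq j\leq i}[2j]^{-1}\Theta$ becomes constant at some index $i=i_0(g)$. By (F1), the point $Q$ has infinite order and $J_f$ is simple over $\Q$. The positive multiples of $2Q$ are therefore Zariski dense in $J_f$, and they do not all lie on $\Theta$. Hence $2jQ\notin\Theta$ for some $1\leq j\leq i_0$. Apply Lemma \ref{lem_theta} to $2jQ$, and take $c_1=m/(8i_0^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_height}}

Fix a projective embedding of $\cJ$ over $\mathcal S$ by a power of $\cL$. The Silverman--Tate theorem (\cite[Theorem A]{Sil}; see also \cite[Theorem A.1]{DGH}) says that the resulting naive and canonical heights on $J_f$ differ by $O_g(1+\log\Ht(f))$. The map $(f,P)\mapsto P-P_\infty$ is a morphism from the family of affine curves to $\cJ$, and a morphism increases naive heights at most linearly. The equation $y^2=f(x)$ bounds $h(y)$ in terms of $h(x)$ and $\Ht(f)$. So there is $c_2=c_2(g)>0$ such that
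\begin{equation}\label{eq_upper}
\hat h(P)\leq c_2\big(h(x(P))+\log X+1\big)
\end{equation}
for all $f\in\cF(X)$ and all $P\in C_f(\Q)-\{P_\infty\}$.

Given $N$, choose $k\geq1$ with $4^kc_1\geq c_2(N+2)$. This choice does not depend on $Z$. By Theorem \ref{thm_selmer}, all but $o(X^{n+1})$ of the $f\in\cF_Z(X)$ satisfy $C_f(\Q)\subset2^kJ_f(\Q)$. For such $f$, any rational point $P\neq P_\infty$ equals $2^kQ$ for a nonzero $Q\in J_f(\Q)$. Theorem \ref{thm_LS} and \eqref{eq_upper} then give
\[ h(x(P))\geq c_2^{-1}4^k\hat h(Q)-\log X-1\geq(N+1)\log X-O_{g,k,Z}(1). \]
For large $X$ this exceeds $N\log\Ht(f)$. Letting $X\to\infty$ and then $Z\to\infty$, and using Proposition \ref{prop_family}, completes the proof. \qed

\end{document}
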